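\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,booktabs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\sel}{sel}
\DeclareMathOperator{\TV}{TV}
\newcommand{\pparagraph}[1]{\medskip\noindent{\bfseries #1.}~}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A Superlogarithmic Integrality Gap for Feedback Arc Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

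\begin{document}
\maketitle

\begin{abstract}
We study how well the cycles of a {\em directed} graph certify the cost of making it acyclic. Seymour proved in 1995 that the natural linear programs for feedback arc set and feedback vertex set have integrality gap $O(\log n\log\log n)$, and his argument underlies the best known approximation algorithms. The known lower bound is $\Omega(\log n)$. We show that the gap is $\Omega(\log n\sqrt{\log\log n})$, so the upper bound cannot be improved to $O(\log n)$. Specifically, we construct $n$-vertex digraphs in which every cycle has length $\Omega(\log n\sqrt{\log\log n})$, although every set of more than $n/2$ vertices contains a cycle. The same digraphs show that directed low-diameter decompositions must lose a factor $\Omega(\log n\sqrt{\log\log n})$, and that the Erd\H{o}s--P\'osa function of directed cycles is $\Omega(k\log k\sqrt{\log\log k})$. Both bounds separate directed from undirected graphs, where the answers are $\Theta(\log n)$ and $\Theta(k\log k)$.
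\end{abstract}

\section{Introduction}

An undirected graph that is far from acyclic must have a short cycle. If a constant fraction of its $n$ vertices have to be deleted to leave a forest, then some cycle has length $O(\log n)$, and expanders show that this is tight. For directed graphs (digraphs), the known bound is weaker by a factor of $\log\log n$. The same extra factor appears in approximation algorithms for vertex ordering problems and in the decompositions used to compute directed shortest paths.

Our starting point is the minimum feedback arc set problem: order the vertices of a digraph so that as few edges as possible point backward. Chakrabarti, Ghosh, McGregor, and Vorotnikova~\cite{CGMV} studied it on data streams. They gave small-space approximation algorithms for tournaments and proved that general digraphs need much more space. Tournaments are special in the offline setting too, because there a fractional packing of triangles certifies the optimum up to a constant factor~\cite{ACN}. In a general digraph one must pack cycles of all lengths, and rounding the corresponding linear program gives the ratio $O(\log n\log\log n)$~\cite{Seymour,ENSS} that is the benchmark in~\cite{CGMV}.

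Is the value of this linear program always within $O(\log n)$ of the optimum? To our knowledge, the question has been open since Seymour's work. We answer it in the negative.

\pparagraph{Previous Work}
Leighton and Rao~\cite{LR} gave an $O(\log^2 n)$-approximation for feedback arc set. Seymour~\cite{Seymour} showed that a digraph with fractional cycle packing number $t$ has a feedback vertex set of size $O(t\log t\log\log t)$, and Even et al.~\cite{ENSS} made this algorithmic. Expander-based examples give the lower bound $\Omega(t\log t)$; see~\cite{Seymour}. On the computational side, constant-factor approximation is hard under the Unique Games Conjecture~\cite{GHMRC}, and a recent preprint establishes NP-hardness~\cite{OAI}.

Erd\H{o}s and P\'osa~\cite{EP} proved that an undirected graph without $k$ disjoint cycles has a feedback vertex set of size $O(k\log k)$, which is tight. Reed et al.~\cite{RRST} proved that some bound $f(k)$ holds for digraphs. The best lower bound we know of is $f(k)=\Omega(k\log k)$, which they attribute to Alon.

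Directed low-diameter decompositions are a main tool in the negative-weight shortest path algorithm of Bernstein, Nanongkai, and Wulff-Nilsen~\cite{BNW}. Bringmann et al.~\cite{BFHL} used Seymour's technique to reduce their loss to $O(\log n\log\log n)$. In undirected graphs the optimal loss is $\Theta(\log n)$~\cite{Bartal}.

\subsection{Results}

\begin{table}[!hbt]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l c c c}
\toprule
{\bf Quantity} & {\bf Previous Lower} & {\bf New Lower} & {\bf Known Upper}\\
\midrule
Gap for feedback arc set & $\Omega(\log n)$ & $\Omega(\log n\sqrt{\log\log n})$ & $O(\log n\log\log n)$\\
Gap for feedback vertex set & $\Omega(\log n)$ & $\Omega(\log n\sqrt{\log\log n})$ & $O(\log n\log\log n)$\\
Decomposition loss & $\Omega(\log n)$ & $\Omega(\log n\sqrt{\log\log n})$ & $O(\log n\log\log n)$\\
Erd\H{o}s--P\'osa function & $\Omega(k\log k)$ & $\Omega(k\log k\sqrt{\log\log k})$ & finite\\
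\bottomrule
\end{tabular}
\caption{Bounds for digraphs. The terms are defined in Section~\ref{sec:prelim}.}
\label{table:results}
\end{table}

\pparagraph{Digraphs of Large Girth}
All of our results follow from one construction.

\begin{theorem}\label{thm:main}
For every sufficiently large $n$, there is an $n$-vertex digraph in which every cycle has length $\Omega(\log n\sqrt{\log\log n})$ and every feedback vertex set has size at least $n/2$.
\end{theorem}

Section~\ref{sec:construction} describes the construction and bounds its girth. Section~\ref{sec:soundness} shows that its cycles are expensive to break, and Section~\ref{sec:consequences} completes the proof.

\pparagraph{Integrality Gaps, Decompositions, and Disjoint Cycles}
In Section~\ref{sec:consequences} we also derive the bounds in Table~\ref{table:results}. They are unconditional and do not depend on a model of computation. In particular, no algorithm, streaming or otherwise, can be shown to be an $O(\log n)$-approximation by comparing its output with a fractional cycle packing. We do not rule out such a ratio by other methods, and a factor $\sqrt{\log\log n}$ remains between our lower bound and Seymour's upper bound.

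\pparagraph{Techniques}
The usual example uses one expander with $2^{\Theta(b)}$ vertices to force cycles of length $\Omega(b)$. We use $\Theta(K)$ expanders, called {\em boards}, and share them among $K$ {\em levels}. Each level keeps a pebble on some of the boards and pays a price whenever that pebble moves. Every cycle forces some level to move many of its pebbles a long way. A level's prices come in $J$ scales: scale $j$ has $2^j$ boards, each with price proportional to $2^{-j}$. This profile is suggested by the worst case of Seymour's ball-growing argument. The scales add up, so cycles become $J$ times longer than one scale would make them.

The main task is to show that cycles do not also become $J$ times cheaper to break. The levels are arranged lexicographically, which makes their effects on a board behave like martingale differences. These effects add in squares, and the sum of squares is dominated by one scale.

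\subsection{Models and Preliminaries}\label{sec:prelim}

\pparagraph{Feedback Sets and Their Relaxations}
Cycles and walks in a digraph are directed, and the {\em girth} is the length of a shortest cycle. A {\em feedback arc set} is a set of edges meeting every cycle, and a {\em feedback vertex set} is a set of vertices meeting every cycle. Write $\beta_G$ and $\tau_G$ for their minimum sizes in $G$. The relaxation $\beta^*_G$ is the minimum total of nonnegative edge weights that give every cycle weight at least $1$, and $\tau^*_G$ is the same with vertex weights. By duality, these are the fractional cycle packing numbers. The {\em integrality gaps} are $\beta_G/\beta_G^*$ and $\tau_G/\tau_G^*$.

Given edge lengths and a bound $\Delta$, a {\em low-diameter decomposition with loss $L$} is a random set of edges with two properties. Each edge of length $d$ is included with probability at most $Ld/\Delta$. After the set is removed, any two vertices in the same strongly connected component are within distance $\Delta$ of each other in the original digraph.

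\pparagraph{Expanders}
For a prime $q$, let $X=\FF_q^2\setminus\{0\}$ and let $\Sigma$ consist of the four matrices
$\left(\begin{smallmatrix}1&\pm1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\ \pm1&1\end{smallmatrix}\right)$.
The {\em neighbors} of $x\in X$ are the points $Ax$ with $A\in\Sigma$. This relation is symmetric. The following is the only substantial external result we use.

\begin{fact}[Selberg; see {\cite[Section 4.4]{Lubotzky}}]\label{fact:expander}
The Cayley graphs of $\mathrm{SL}_2(\FF_q)$ with generators $\Sigma$ have edge expansion at least a positive constant independent of $q$.
\end{fact}

Since $\mathrm{SL}_2(\FF_q)$ acts transitively on $X$, there is an absolute constant $C_0$ such that every map $\varphi\colon X\to\ell_1$ satisfies
\begin{equation}\label{eq:poincare}
\EE_{x,x^*}\|\varphi(x)-\varphi(x^*)\|_1\le C_0\,\EE_{x,A}\|\varphi(x)-\varphi(Ax)\|_1,
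\end{equation}
where $x,x^*\in X$ and $A\in\Sigma$ are uniform and independent. For indicator functions this is edge expansion. The general case follows by integrating over the level sets of each coordinate.

\pparagraph{Other Notation and Terminology}
We write $[k]=\{1,\dots,k\}$, $\one$ for the all-ones vector, $\be_i$ for the $i$th unit vector, and $\TV$ for total variation distance. Vectors are compared coordinatewise.

\section{A Weighted Digraph with Only Long Cycles}\label{sec:construction}

Let $J$ be a sufficiently large integer. Put $s_j=2^{j(j+1)/2}$ and $K=s_{J+1}$, and let $b\ge K^3$ be an integer. Set
\[
m=2^{J+1}-2\le K,\qquad Y=K^4,\qquad Z=b^3,\qquad T=2^{K^3}.
\]
Fix a prime $q$ with $2^{4b}<q<2^{4b+1}$ and a generator $\kappa$ of $\FF_q^\times$.

Call $x\in X$ {\em generic} if it is not an eigenvector of any non-scalar product of at most $b$ matrices from $\Sigma$. There are at most $5^b$ such products, each with at most $2(q-1)$ eigenvectors in $X$. So at most a $2^{-b}$ fraction of $X$ is non-generic.

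\subsection{Levels, Boards, and Prices}

The levels are the integers $i\in[K]$. For $j\in[J]$, level $i$ {\em uses} board $p$ at {\em scale} $j$ if
\[
p-i\in\{s_j,\,2s_j,\,\dots,\,2^js_j\}.
\]
These sets are disjoint, because $2^js_j=s_{j+1}/2$. We then call $(i,p)$ a {\em pebble}, with {\em price} $\pi_{ip}=K^2/2^j$. At most $2K$ boards are used. Sums involving $\pi_{ip}$ range over pebbles only.

Let $e(p)$ be the last level that uses $p$. For a pebble $(i,p)$, let $\ell(i,p)$ be one less than the next level after $i$ that uses $p$; if there is no such level, put $\ell(i,p)=i$. For fixed $p$, the intervals $[i,\ell(i,p)]$ are disjoint and contained in $[e(p)]$.

\begin{lemma}\label{lem:prices}
The prices have the following properties.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item Each level has $m$ pebbles, of total price $JK^2$. Each board has at most $m$ pebbles, of total price at most $JK^2$.
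\item For each level $i$ and each $\rho>0$, we have $\sum_p\min(1,\pi_{ip}/\rho)^2\le4K^2/\rho$.
\item For all levels $i,h$, the pebbles $(i,p)$ with $\ell(i,p)<h\le e(p)$ have total price at most $K^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is immediate. For (b), put $x=K^2/\rho$. The sum is at most $\sum_{2^j\le x}2^j+\sum_{2^j>x}x^2/2^j\le4x$.

For (c), suppose that $(i,p)$ has scale $j$ and $\ell(i,p)<h\le e(p)$. The next level using $p$ is at least $i+s_j/2$, and $e(p)<p$. Hence $s_j/2\le h-i<s_{j+1}/2$. Thus $h-i$ determines $j$, and one scale has total price $K^2$.
\end{proof}

\subsection{States and Moves}

A {\em state} $(y,c,z)$ consists of a {\em debt} $y_i\in[Y]$ and a {\em counter} $c_i\in\{-Z,\dots,Z\}$ for each level, and a position $z_{ip}\in X$ for each pebble. The {\em $i$th block} of the state is $(y_i,c_i,(z_{ip})_p)$.

\begin{definition}
An {\em $i$-twist} of $z$ is obtained as follows. Choose a set $P$ of boards used by level $i$ such that $\sum_{p\in P}\pi_{ip}\ge JK^2/2$ and $z_{ip}$ is generic for every $p\in P$. For each $p\in P$, choose $t_p\in[T]$ and multiply the positions of {\em all} pebbles on board $p$ by the scalar $\kappa^{t_p}$.
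\end{definition}

The digraph $\Gamma$ has the states as its vertices and the following moves as its edges. A move is allowed whenever its result is a state, and it changes only the coordinates mentioned.
\begin{description}[font=\normalfont\itshape,itemsep=0pt,labelindent=\parindent]
\item[Borrow:] Increase one debt by $1$.
\item[Slide:] Move one pebble $(i,p)$ to a neighbor of its position, and increase $y_i$ by $\pi_{ip}$.
\item[Tick at level $i$:] Increase $c_i$ by a positive amount, and replace all blocks after the $i$th arbitrarily.
\item[Reset at level $i$:] Replace $z$ by an $i$-twist, replace $y$ by $y+\one$, and set $c_i$ arbitrarily.
\item[Repay:] Replace $y$ by $y-\one$, and increase $c_K$ by $1$.
\end{description}
Only repay moves will count toward the length of a cycle, and only they may be deleted.

\begin{lemma}\label{lem:girth}
Every nonempty closed walk in $\Gamma$ has at least $bJK^2/2$ repay moves.
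\end{lemma}
\begin{proof}
Suppose that the walk has $L<bJK^2/2$ repay moves. It cannot consist of borrows and slides alone, since these increase the total debt. Let $i$ be the smallest level of a tick or reset on the walk, where a repay counts as a tick at level $K$. The walk contains a reset at level $i$, for otherwise $c_i$ would increase and never decrease. Let $P$ be the set of boards twisted by this reset.

No tick on the walk replaces the $i$th block. So $y_i$ decreases by exactly $L$ in total, and therefore increases by exactly $L$. It follows that the walk has at most $L$ resets, and that $\sum_p\pi_{ip}N_p\le L$, where $N_p$ counts the slides of pebble $(i,p)$.

Take $p\in P$, and let $x$ be the position of $(i,p)$ just before the chosen reset. Scalars commute with matrices, so following the walk once around gives $x=\kappa^tWx$, where $W$ is a product of $N_p$ matrices from $\Sigma$ and
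\[
1\le t\le LT\le b^22^b<(q-1)/2.
\]
Thus $x$ is an eigenvector of $W$ with eigenvalue $\kappa^{-t}\ne\pm1$. As $\det W=1$, the matrix $W$ is not scalar. Since $x$ is generic, $N_p>b$. Summing over $P$ gives $L>bJK^2/2$, a contradiction.
\end{proof}

\subsection{Weights}

We weight the states so that the pebbles on each board usually lie close together. A board then accounts for only $O(b)$ bits of a typical state, however many levels use it.

For $x\in X$, let $\nu_x$ be the law of the endpoint of a random walk from $x$ that takes exactly $t\ge0$ steps with probability $2^{-t-1}$. Each step applies a uniform element of $\Sigma$. The expected number of visits of this walk to $w$ is $2\nu_x(w)$. For $A\in\Sigma$ and $\theta\in[0,1]$, put
\[
\nu_{x,A,\theta}=(1-\theta)\nu_x+\theta\nu_{Ax}.
\]
Conditioning on the first step gives $\nu_x\ge\nu_{Ax}/8$, and likewise $\nu_{Ax}\ge\nu_x/8$. Therefore
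\begin{equation}\label{eq:dominate}
\nu_x+\nu_{Ax}\le16\,\nu_{x,A,\theta}.
\end{equation}

\begin{definition}
The distribution $\mu$ on states is as follows. Choose $y$ and $c$ uniformly and independently. Independently for each board, choose $x$, $A$, and $\theta$ uniformly, and then draw the positions of its pebbles independently from $\nu_{x,A,\theta}$.
\end{definition}

We also write $\mu$ for the law of $z$. Each pebble is uniform on $X$, and $\mu$ is invariant under multiplying all pebbles on one board by $\kappa$.

A set $B$ of states is {\em blocking} if deleting the repay moves out of $B$ makes $\Gamma$ acyclic. Here is the key property of the construction.

\begin{proposition}\label{prop:blocking}
There is an absolute constant $\eps>0$ such that, for all sufficiently large $J$ and all $b\ge K^3$, every blocking set $B$ has $\mu(B)>\eps/K$.
\end{proposition}

\section{The Cost of Breaking All Cycles}\label{sec:soundness}

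This section proves Proposition~\ref{prop:blocking}. Suppose that $B$ is blocking and $\mu(B)\le\eps/K$. The small constant $\eps$ is fixed in Lemma~\ref{lem:lists}, and $J$ is large in terms of $\eps$.

From a topological ordering we extract labels that must change under every twist. We then show that moving the pebbles of one board typically produces only a short list of labels. A pigeonhole argument finds a twist that leaves the label unchanged.

\subsection{From an Ordering to Labels}

The next lemma removes the counters. It makes the labels stable by choosing a random radius, a device familiar from metric partitioning~\cite{CKR}.

\begin{lemma}\label{lem:labels}
There are integer-valued functions $\lambda_1,\dots,\lambda_K$ of $(y,z)$ with the following properties, where $\chi_i=(\lambda_1,\dots,\lambda_i)$.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $\lambda_i$ depends only on the debts and pebbles of levels at most $i$, and is nondecreasing in $y$.
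\item If $z'$ arises from $z$ by moving pebble $(i,p)$ to a neighbor, then $\chi_K(y,z)\le\chi_K(y+\pi_{ip}\be_i,z')$.
\item If $z'$ is an $i$-twist of $z$, then $\lambda_i(y,z)<\lambda_i(y+\one,z')$.
\item With $\mu$-probability at least $1-5\eps/K$, we have $y-\one\in[Y]^K$ and $\chi_K(y-\one,z)=\chi_K(y,z)$.
\end{enumerate}
Parts (b) and (c) apply whenever both debt vectors lie in $[Y]^K$.
\end{lemma}
\begin{proof}
Add to $B$ all states that have no repay move. This adds weight at most $K/Y+1/Z=O(K^{-3})$. Let $N$ be the number of states, so that $\log N=O(bK^2)$. Let $f$, with values in $[N]$, be a topological ordering of $\Gamma$ without the repay moves out of $B$.

For an interval $I$ of positive integers, let $\sel I$ be its unique element divisible by the highest power of $2$. If both endpoints of $I'$ are at least the corresponding endpoints of $I$, then $\sel I'\ge\sel I$. Indeed, otherwise the two selected elements would both lie in $I\cap I'$, contradicting uniqueness. Moreover, along an increasing chain of subintervals of $[N]$, the selected element changes at most $\log_2N$ times.

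Choose the counter vector $c$ uniformly, and choose $r_1,\dots,r_K$ independently and uniformly from $\{2,\dots,Z-2\}$. Let $S_i(y,z;a)$ be the set of states whose first $i$ blocks agree with those of $(y,c,z)$, except that the $i$th counter is $a$. Because of the ticks, $f$ places all of $S_i(y,z;a)$ before all of $S_i(y,z;a+1)$. Let $I_i(y,z;a,a')$ be the smallest interval containing the $f$-values of $S_i(y,z;a),\dots,S_i(y,z;a')$. Define
\[
\lambda_i(y,z)=\sel I_i(y,z;-r_i,r_i).
\]

This depends only on the first $i$ blocks. A borrow or slide at a level at most $i$ maps each $S_i(y,z;a)$ bijectively onto the corresponding set for the new $(y,z)$, and it increases $f$. It therefore raises both endpoints of the interval. This proves (a) and (b).

For (c), start from any state of $S_i(y,z;a)$ with $|a|\le r_i$. Tick the $i$th counter to $Z$, installing the later debts and pebbles of $(y,z)$. Reset to $(y+\one,z')$ with counter $-Z$. One more tick reaches any state of $S_i(y+\one,z';a')$ with $|a'|\le r_i$. So the second interval lies entirely above the first.

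It remains to prove (d) on average over $c$ and the $r_i$; we then fix a good choice. Let $D_i$ be the event $S_i(y,z;c_i)\subseteq B$, and let $D_0$ be the empty event. Then $D_0\subseteq D_1\subseteq\dots\subseteq D_K$ and $\Pr[D_K]=\mu(B)$. Let $D_i'$ be the event that $S_i(y,z;r_i)$ or $S_i(y,z;-r_i)$ is contained in $B$. Since $c_i$ is uniform and independent of everything else,
\[
\Pr[D'_i\setminus D_{i-1}]\le\frac{2Z+1}{Z-3}\Pr[D_i\setminus D_{i-1}]\le3\Pr[D_i\setminus D_{i-1}].
\]
Hence the event $D=D_K\cup D_1'\cup\dots\cup D_K'$ has probability at most $4\mu(B)$.

Call $(y,z)$ {\em stable} if $\sel I_i(y,z;-r_i+2,r_i-2)=\sel I_i(y,z;-r_i-2,r_i+2)$ for every $i$. A fixed $(y,z)$ is unstable with probability at most $4K\log_2N/(Z-3)=O(K^{-3})$.

Suppose that $D$ does not occur, so that $y-\one\in[Y]^K$, and that $(y,z)$ and $(y-\one,z)$ are both stable. For $a=\pm r_i$, some repay move out of $S_i(y,z;a)$ survives. It ends in $S_i(y-\one,z;a)$ or $S_i(y-\one,z;a+1)$. So all of $S_i(y,z;a-1)$ precedes all of $S_i(y-\one,z;a+2)$. By stability,
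\[
\lambda_i(y,z)=\sel I_i(y,z;-r_i-1,r_i-1)\le\sel I_i(y-\one,z;-r_i+2,r_i+2)=\lambda_i(y-\one,z).
\]
Part (a) gives the reverse inequality. The total failure probability is at most $4\eps/K+O(K^{-3})\le5\eps/K$.
\end{proof}

\subsection{Charging the Boundary to Pebbles}

Fix $z$. Call $y$ {\em interior} if $y-\one\in[Y]^K$ and $\chi_K(y-\one,z)=\chi_K(y,z)$, and a {\em boundary point} otherwise. Let $\sigma(z)$ be the fraction of boundary points, so that $\EE\,\sigma(z)\le5\eps/K$.

An {\em $i$-line} is obtained by fixing all debts except $y_i$. The values of $\chi_h$ divide it into intervals, by monotonicity, and we call these {\em $h$-runs}. A run is {\em solid} if it contains an interior point. Let $n_{i,h}(z)$ be the total number of solid $h$-runs on all $i$-lines, divided by $Y^K$. This is nondecreasing in $h$. Let $\rho_i(y,z)$ be the number of points in the $K$-run through $y$ on its $i$-line. For each pebble, define
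\begin{align*}
\phi_{ip}(z)&=\EE_y\big[\min(1,\pi_{ip}/\rho_i(y,z))^2\big],\\
\cost_{ip}(z)&=\phi_{ip}(z)+\pi_{ip}\big(n_{i,e(p)}(z)-n_{i,\ell(i,p)}(z)\big)+\sigma(z).
\end{align*}
Although each level's total price carries a factor $J$, the total cost does not.

\begin{lemma}\label{lem:budget}
$\sum_{(i,p)}\EE_z\cost_{ip}(z)\le40\eps K$.
\end{lemma}
\begin{proof}
Fix $z$ and omit it from the notation. We first show that
\begin{equation}\label{eq:area}
\sum_i n_{i,K}\le\sigma+K^2/Y.
\end{equation}
Represent a solid $K$-run on an $i$-line by $(y,i)$, where $y$ is its largest point. By monotonicity, $y$ is interior. Discard the at most $K^2Y^{K-1}$ pairs in which some coordinate of $y$ equals $Y$. For a remaining pair, let $w=y+\be_i+\dots+\be_K$. Walk from $w-\one$ to $w$ by adding $\be_1,\dots,\be_K$ in order. The first $i-1$ steps stay between $y-\one$ and $y$, so they preserve $\chi_K$. The $i$th step leaves $y$ and changes $\chi_K$. Thus $w$ is a boundary point, and it determines $i$ and $y$. This proves~\eqref{eq:area}.

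Next, fix $i$. Points outside solid runs are boundary points, and the sum of $1/\rho_i$ over a $K$-run is $1$. So Lemma~\ref{lem:prices}(b) gives
\[
\sum_p\phi_{ip}\le4K^2n_{i,K}+m\sigma.
\]
Write $n_{i,e(p)}-n_{i,\ell(i,p)}$ as the sum of the nonnegative increments $n_{i,h}-n_{i,h-1}$ over $\ell(i,p)<h\le e(p)$. Lemma~\ref{lem:prices}(c) then gives
\[
\sum_p\pi_{ip}\big(n_{i,e(p)}-n_{i,\ell(i,p)}\big)\le K^2n_{i,K}.
\]
By~\eqref{eq:area}, the total cost is at most $5K^2(\sigma+K^2/Y)+2Km\sigma\le7K^2\sigma+5$. Now take expectations.
\end{proof}

\subsection{Moving One Pebble}

Fix a board $p$ and a function $F$ from the values of $\chi_{e(p)}$ to $[0,1]$. For a given $z$, and uniform $y$, put
\[
u(y)=F(\chi_{e(p)}(y,z)),\qquad u_h=\EE[u\mid y_1,\dots,y_h],\qquad\Phi(z)=\EE_y u.
\]
For each level $i$ that uses $p$, let $V_i(z)=\EE_y(u_{\ell(i,p)}-u_{i-1})^2$. These are variances of martingale increments over disjoint intervals, so
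\begin{equation}\label{eq:variance}
\sum_iV_i(z)\le1\qquad\text{for every }z.
\end{equation}
For $0<\alpha\le1$, define $\Psi_i(z)=\alpha V_i(z)+(72/\alpha)\cost_{ip}(z)$.

\begin{lemma}\label{lem:slide}
If $z'$ arises from $z$ by moving pebble $(i,p)$ to a neighbor, then
\[
|\Phi(z)-\Phi(z')|\le\Psi_i(z)+\Psi_i(z').
\]
\end{lemma}
\begin{proof}
Write $\pi=\pi_{ip}$, $\ell=\ell(i,p)$, and $e=e(p)$. Primes denote quantities defined for $z'$.

Fix an $i$-line. For a value $L$ of $\chi_\ell$ or $\chi_e$, let $R_L$ and $R'_L$ be its runs under $z$ and $z'$; either may be empty. Applying Lemma~\ref{lem:labels}(b) in both directions gives
\[
\chi_K(y-\pi\be_i,z)\le\chi_K(y,z')\le\chi_K(y+\pi\be_i,z).
\]
So $y\in R'_L$ whenever both of $y\pm\pi\be_i$ lie in $R_L$. By this and symmetry,
\begin{equation}\label{eq:runs}
|R_L\setminus R'_L|\le2\pi,\qquad|R'_L\setminus R_L|\le2\pi.
\end{equation}

For each value $M$ of $\chi_\ell$ that occurs on the line under $z$ or $z'$, define
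\[
t_M=|R_M|+|R'_M|,\qquad
\xi_M=\frac{|R_M|-|R'_M|}{t_M},\qquad
\bar u_M=\frac1{t_M}\Big(\sum_{R_M}u+\sum_{R'_M}u'\Big).
\]
Summing over the line,
\begin{equation}\label{eq:split}
\sum u-\sum u'=\sum_M\xi_Mt_M\bar u_M+\sum_ME_M,\qquad
E_M=\sum_{L}\big(F(L)-\bar u_M\big)\big(|R_L|-|R'_L|\big),
\end{equation}
where $L$ ranges over the values of $\chi_e$ that extend $M$. We divide~\eqref{eq:split} by $Y$, average over lines, and bound the two terms separately.

\medskip\noindent{\em The error term.}~
Let $k$ and $k'$ be the numbers of solid $e$-runs in $R_M$ and $R'_M$, and put $x_M=\max(k-1,0)+\max(k'-1,0)$. Let $d_M$ be the number of boundary points of $z$ in $R_M$ plus the number of boundary points of $z'$ in $R'_M$. We claim that
\begin{equation}\label{eq:error}
|E_M|\le
\begin{cases}
t_M&\text{if }t_M\le8\pi,\\
6\pi x_M+5d_M&\text{otherwise.}
\end{cases}
\end{equation}
The bound $|E_M|\le t_M$ is trivial, so assume $t_M>8\pi$. The non-solid runs have total length at most $d_M$, so~\eqref{eq:runs} gives $|E_M|\le2\pi(k+k')+d_M$. There are three cases.
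\begin{itemize}[itemsep=1pt]
\item {\em Case 1: $x_M\ge1$.} Then $k+k'\le3x_M$, and the claim follows.
\item {\em Case 2: $x_M=0$ and $d_M\ge\pi$.} Then $k+k'\le2$, so $|E_M|\le5d_M$.
\item {\em Case 3: $x_M=0$ and $d_M<\pi$.} By symmetry, assume $|R_M|>4\pi$. Then $R_M$ has exactly one solid $e$-run $R_L$, and $|R_L|>3\pi$. By~\eqref{eq:runs}, $|R'_L|>\pi>d_M$, so $R'_L$ is the solid $e$-run of $R'_M$. All other $e$-runs in $R_M$ and $R'_M$ have total length at most $d_M$. Hence $|F(L)-\bar u_M|\le d_M/t_M$, and $|E_M|\le2d_M$.
\end{itemize}

A point counted in some $t_M\le8\pi$ has $\rho_i\le8\pi$, and such points have density at most $64\phi_{ip}$. The normalized average of $\sum_Mx_M$ is $(n_{i,e}-n_{i,\ell})+(n'_{i,e}-n'_{i,\ell})$, and that of $\sum_Md_M$ is $\sigma+\sigma'$. By~\eqref{eq:error}, the error term contributes at most $64(\cost_{ip}(z)+\cost_{ip}(z'))$ in absolute value.

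\medskip\noindent{\em The main term.}~
On every line, put $\xi(y)=\xi_M$ for $y\in R_M$, and $\xi'(y)=\xi_M$ for $y\in R'_M$. The main term contributes $\EE[u\xi]+\EE[u'\xi']$. By~\eqref{eq:runs}, $|\xi(y)|\le\min(1,2\pi/\rho_i(y,z))$, and similarly for $\xi'$. Thus
\[
Q:=\EE\,\xi^2+\EE\,\xi'^2\le4\big(\phi_{ip}(z)+\phi_{ip}(z')\big).
\]
On each line,
\[
\sum\xi+\sum\xi'=\sum_M\xi_Mt_M=0,\qquad
\sum\xi-\sum\xi'=\sum_M\xi_M^2t_M=\sum\xi^2+\sum\xi'^2.
\]
Since $u_{i-1}\in[0,1]$ is constant on the line, it follows that $|\EE[u_{i-1}\xi]|\le Q/2$. By Lemma~\ref{lem:labels}(a), $\xi$ depends only on $y_1,\dots,y_\ell$. Therefore
\[
|\EE[u\xi]|=|\EE[u_\ell\xi]|\le|\EE[(u_\ell-u_{i-1})\xi]|+\frac Q2\le\alpha V_i(z)+\frac{\EE\,\xi^2}{\alpha}+\frac Q2.
\]
The same argument applies to $z'$. So the main term contributes at most $\alpha(V_i(z)+V_i(z'))+2Q/\alpha$ in absolute value. Adding the two contributions proves the lemma.
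\end{proof}

\subsection{Moving a Whole Board}

We now sum Lemma~\ref{lem:slide} over the pebbles of a board by differentiating a product measure, as in the Margulis--Russo formula (see~\cite{ODonnell}). Write $z^{-p}$ for the positions of the pebbles on all boards other than $p$. Put $H=Y^K5^{Km}=2^{O(K^2)}$.

\begin{lemma}\label{lem:lists}
If $\eps$ is a sufficiently small absolute constant, then there are lists $\cL_p(z^{-p})$, each of size at most $H$, such that
\[
\sum_p\Pr_\mu\big[\chi_{e(p)}(y,z)\notin\cL_p(z^{-p})\big]\le K/10.
\]
\end{lemma}
\begin{proof}
Fix $p$, $z^{-p}$, $x$, and $A$. Let $\EE_\theta$ denote expectation when the pebbles on $p$ are drawn independently from $\nu_{x,A,\theta}$. Let $\Lambda_{x,A,\theta}$ be the resulting law of $\chi_{e(p)}(y,z)$, with $y$ uniform. Write $\Lambda_x=\Lambda_{x,A,0}$, which does not depend on $A$, and note that $\Lambda_{x,A,1}=\Lambda_{Ax}$.

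For any $F$ as above,
\[
\frac{d}{d\theta}\EE_\theta\Phi=\sum_i\EE_\theta\Big[\EE_{z_{ip}\sim\nu_{Ax}}\Phi-\EE_{z_{ip}\sim\nu_x}\Phi\Big].
\]
To bound the $i$th term, fix the other pebbles. Run the walks defining $\nu_x$ and $\nu_{Ax}$, and join their starting points by the edge from $x$ to $Ax$. This gives a walk between the two endpoints, and its expected number of visits to $w$ is $2\nu_x(w)+2\nu_{Ax}(w)$. Apply Lemma~\ref{lem:slide} to each of its edges. Each visit is charged at most twice, so by~\eqref{eq:dominate} the $i$th term is at most $64\,\EE_\theta\Psi_i$ in absolute value. Using~\eqref{eq:variance},
\[
\Big|\frac{d}{d\theta}\EE_\theta\Phi\Big|\le64\Big(\alpha+\frac{72}\alpha\,\EE_\theta\sum_i\cost_{ip}\Big).
\]
The right side does not depend on $F$. Its integral over $\theta\in[0,1]$ therefore bounds $\sup_\theta\TV(\Lambda_{x,A,\theta},\Lambda_x)$. Averaging over $z^{-p}$, $x$, and $A$, we get
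\[
\EE\sup_\theta\TV(\Lambda_{x,A,\theta},\Lambda_x)\le\eta_p:=64\Big(\alpha+\frac{72}\alpha\sum_i\EE_{z\sim\mu}\cost_{ip}(z)\Big).
\]
In particular, $\EE\,\TV(\Lambda_x,\Lambda_{Ax})\le\eta_p$. For an independent uniform $x^*\in X$, inequality~\eqref{eq:poincare} and the triangle inequality give
\[
\EE\,\TV(\Lambda_{x,A,\theta},\Lambda_{x^*})\le(C_0+1)\eta_p.
\]

Given $z^{-p}$ and $x^*$, list all values of $\chi_{e(p)}(y,z)$ for which every pebble on $p$ is within distance $K$ of $x^*$. This list has size at most $H$ and has $\Lambda_{x^*}$-probability at least $1-m2^{-K}$. Let $\cL_p(z^{-p})$ be the list for the best choice of $x^*$. The failure probability for board $p$ is then at most $(C_0+1)\eta_p+m2^{-K}$.

Take $\alpha=\sqrt\eps$. There are at most $2K$ boards, so Lemma~\ref{lem:budget} gives $\sum_p\eta_p=O(\sqrt\eps K)$. The lemma follows for small $\eps$.
\end{proof}

\subsection{Finding a Twist That Preserves the Label}

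\begin{proof}[Proof of Proposition~\ref{prop:blocking}]
Say that board $p$ is {\em listed} at $(y,z)$ if $\chi_{e(p)}(y,z)\in\cL_p(z^{-p})$. By Lemmas~\ref{lem:prices}(a) and~\ref{lem:lists}, the expected total price of the pebbles on unlisted boards is at most $JK^3/10$. Fix a level $i$ whose share is at most $JK^2/10$. By Markov's inequality, with probability at least $4/5$ its pebbles on listed boards have total price at least $JK^2/2$. With probability at least $1/2$, in addition, $y$ is interior and all pebbles of level $i$ are generic.

Level $i$ uses only $m$ boards. So we can fix $y$, a set $P=\{p_1,\dots,p_k\}$ of these boards with $\sum_{p\in P}\pi_{ip}\ge JK^2/2$, and a set $U_0$ of pebble configurations with $\mu(U_0)\ge2^{-m-1}$, such that the following holds. For every $z\in U_0$, the point $y$ is interior, the pebbles of level $i$ are generic, and every board in $P$ is listed.

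Write $\kappa_p^tz$ for the result of multiplying the pebbles on $p$ by $\kappa^t$. For $a\in[k]$, let $U_a$ consist of those $z\in U_{a-1}$ for which some $t\in[T]$ satisfies
\[
\kappa_{p_a}^tz\in U_{a-1}\qquad\text{and}\qquad\chi_i(y,\kappa_{p_a}^tz)=\chi_i(y,z).
\]
We claim that $\mu(U_{a-1}\setminus U_a)\le H/T$. Write $p=p_a$, fix any $z$, and consider the exponents $t\in[T]$ with $\kappa_p^tz\in U_{a-1}\setminus U_a$. By the definition of $U_a$, they give distinct values of $\chi_i$. As $i\le e(p)$, they give distinct values of $\chi_{e(p)}$, all of which lie in $\cL_p(z^{-p})$. So there are at most $H$ such exponents. The claim follows by averaging over $z$, since $\mu$ is invariant under $\kappa_p$.

Since $T=2^{K^3}>m2^{m+1}H$, there exists $z\in U_k$. Apply the definitions of $U_k,U_{k-1},\dots,U_1$ in turn. This multiplies each board of $P$ by one power $\kappa^t$ with $t\in[T]$, so it produces an $i$-twist $z'$ of $z$. Moreover,
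\[
\lambda_i(y,z')=\lambda_i(y,z)=\lambda_i(y-\one,z),
\]
where the last equality holds because $y$ is interior. This contradicts Lemma~\ref{lem:labels}(c).
\end{proof}

\section{Unweighted Digraphs and Consequences}\label{sec:consequences}

\subsection{Removing the Weights}

\begin{lemma}\label{lem:unweighted}
There is a digraph $G_0$ on $M=2^{O(bK)}$ vertices with girth at least $bJK^2/2$ and $\tau_{G_0}\ge\eps M/(2K)$.
\end{lemma}
\begin{proof}
Call a state {\em typical} if, on each board, all pebbles are within distance $K+1$ of a common point. The other states have total weight at most $Km2^{-K}$. The number of typical states is at most
\[
N_0:=\big(Y(2Z+1)\big)^K\,(q^2)^{2K}\,5^{(K+1)Km}=2^{O(bK)}.
\]
Put $M=\lceil4KN_0/\eps\rceil$. Give $G_0$ exactly $\lfloor M\mu(s)\rfloor$ copies of each state $s$, and add isolated vertices to reach a total of $M$. Put an edge from each copy of $s$ to each copy of $s'$ whenever $\Gamma$ has a walk from $s$ to $s'$ that begins with a repay move and contains no other repay move. The girth bound follows from Lemma~\ref{lem:girth}.

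The weight lost in rounding is
\[
\sum_s\big(\mu(s)-\lfloor M\mu(s)\rfloor/M\big)\le N_0/M+Km2^{-K}\le\eps/(2K).
\]
Given a feedback vertex set $S$ of $G_0$, let $B$ be the set of states with no copy outside $S$. Then $\mu(B)\le|S|/M+\eps/(2K)$. Every cycle of $\Gamma$ contains a repay move. If none of its repay moves started in $B$, their starting states would give a closed walk in $G_0-S$. So $B$ is blocking, and Proposition~\ref{prop:blocking} gives $|S|\ge\eps M/(2K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\lceil4K/\eps\rceil$, and let $G_1$ be the $k$th lexicographic power of $G_0$. Its vertices are $k$-tuples, and it has an edge from $v$ to $w$ if $G_0$ has the corresponding edge in the first coordinate where they differ.

On a cycle of $G_1$, the first non-constant coordinate traces a closed walk in $G_0$. So $G_1$ has girth at least $bJK^2/2$. If a vertex set of $G_1$ is acyclic, then so is its set of first coordinates, and so is each of its fibers. By induction, it contains at most a fraction $(1-\eps/(2K))^k\le1/4$ of the vertices. The number of vertices is $n_1=M^k\le2^{C_1bK^2}$, for an absolute constant $C_1$.

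Given $n$, take the largest $J$ with $C_1K^5\le\log_2n$, and put $b=\lfloor\log_2n/(C_1K^2)\rfloor$. Then $b\ge K^3$ and $n_1\le n$. Since $\log_2K=(J+1)(J+2)/2$, we have $J=\Theta(\sqrt{\log\log n})$, and the girth is $\Omega(J\log n)$.

Finally, replace each vertex by $\lfloor n/n_1\rfloor$ or $\lceil n/n_1\rceil$ pairwise nonadjacent twins, so that there are exactly $n$ vertices. This preserves the girth. An acyclic set now has size at most $(n_1/4)(2n/n_1)=n/2$.
\end{proof}

\subsection{Integrality Gaps, Decompositions, and Disjoint Cycles}

Let $G$ be the digraph of Theorem~\ref{thm:main} and let $g$ be its girth. Form $G'$ by replacing each vertex $v$ with an edge $(v^-,v^+)$ and each edge $(v,w)$ with $(v^+,w^-)$. Mapping each edge of $G'$ to the vertex of $G$ underlying its tail turns a feedback arc set into a feedback vertex set. Hence $\beta_{G'}\ge n/2$.

\begin{corollary}
The integrality gaps for feedback arc set and feedback vertex set in digraphs are $\Omega(\log n\sqrt{\log\log n})$, even without weights.
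\end{corollary}
\begin{proof}
Weight $1/g$ on each vertex of $G$ shows that $\tau^*_G\le n/g$. Weight $1/g$ on each edge $(v^-,v^+)$ shows that $\beta^*_{G'}\le n/g$. Both gaps are therefore at least $g/2$.
\end{proof}

\begin{corollary}
Low-diameter decompositions of $n$-vertex digraphs require loss $\Omega(\log n\sqrt{\log\log n})$ in the worst case, even with polynomially bounded positive integer lengths.
\end{corollary}
\begin{proof}
In $G'$, give the edges $(v^-,v^+)$ length $n^2$ and all others length $1$. The total length is at most $2n^3$, and every cycle has length at least $gn^2$. Take $\Delta=gn^2/3$. No two distinct vertices are within distance $\Delta$ in both directions, so a decomposition must remove a feedback arc set. Its loss $L$ thus satisfies $n/2\le2n^3L/\Delta$, i.e., $L\ge g/12$.
\end{proof}

\begin{corollary}
For every sufficiently large $k$, some digraph has no $k$ vertex-disjoint cycles, yet all of its feedback vertex sets have size $\Omega(k\log k\sqrt{\log\log k})$.
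\end{corollary}
\begin{proof}
Take $n=\lfloor\gamma k\log k\sqrt{\log\log k}\rfloor$ for a small constant $\gamma>0$. Then $G$ has at most $n/g<k$ disjoint cycles, and $\tau_G\ge n/2$.
\end{proof}

\pparagraph{The Remaining Gap}
The construction gains a factor $J$ and uses $K=2^{\Theta(J^2)}$ levels, which accounts for the square root. The wide spacing between scales is needed only for Lemma~\ref{lem:prices}(c). An analysis that worked with $2^{O(J)}$ levels would match Seymour's upper bound. We leave this open.

\end{document}
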